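\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\VCSP}{\operatorname{VCSP}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\EDS}{\textsf{EDS}}
\newcommand{\SIM}{\textsf{SIM}}
\newcommand{\SEDS}{\textsf{SEDS}}
\newcommand{\SDS}{\textsf{SDS}}

\begin{document}
\title{Surjective CSPs and VCSPs of intermediate complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a surjective valued constraint satisfaction problem (VCSP), a solution must use every label. A dichotomy between polynomial time and NP-hardness is known for Boolean languages. Matl and \v{Z}ivn\'y proved one for {\SEDS} languages on three elements, and gave a conditional classification of {\SEDS} languages on larger domains.

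We show that both dichotomies fail with one more label, unless 3-SAT can be solved in time $2^{O(\sqrt{n\log n})}$. Under this assumption, a single relation on three elements has a surjective CSP that is neither in P nor NP-hard. The same holds for its $\{0,1\}$-valued version and for a {\SEDS} language on four elements. All three problems can be solved in time $N^{O(\log N)}$, even with arbitrary fixed lower bounds on how often each label is used.

On larger domains a weaker assumption suffices: a dichotomy for surjective CSPs would imply that every problem in NP can be solved in time $2^{O(n^\varepsilon)}$ for every $\varepsilon>0$.
\end{abstract}

\section{Introduction}

Constraint satisfaction problems (CSPs) on a finite domain are either solvable in polynomial time or NP-hard, and so are their valued generalisations. This paper asks whether that remains true when solutions have to be surjective. We first fix the terminology.

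A \emph{weighted relation} on a finite domain $D$ is a map $\gamma:D^r\to\mathbb{Q}\cup\{\infty\}$, and a \emph{language} $\Gamma$ is a set of weighted relations. All languages constructed here are finite. An \emph{instance} consists of a set $V$ of variables and an objective function $\sum_i w_i\gamma_i(\boldsymbol{x}_i)$, where $w_i\in\mathbb{Q}_{\ge0}$, $\gamma_i\in\Gamma$ and $\boldsymbol{x}_i$ is a tuple of variables. We write $N$ for the size of the instance.

For a fixed $l:D\to\mathbb{N}_0$, the \emph{lower-bounded} problem $\VCSP_l(\Gamma)$ is to minimise the objective over all $s:V\to D$ with $|s^{-1}(d)|\ge l(d)$ for every $d$. The \emph{surjective} problem $\VCSP_s(\Gamma)$ is the case $l\equiv1$. We identify a relation with the weighted relation that is $0$ on its tuples and $\infty$ elsewhere. If $\Gamma$ consists of relations, then $\VCSP_s(\Gamma)$ is a \emph{surjective CSP}.

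Following~\cite{MZ}, $\Gamma$ is \emph{$\ell$-tractable} if $\VCSP_l(\Gamma)$ is solvable in polynomial time for every $l$, and \emph{$\ell$-intractable} if it is NP-hard for some $l$. The terms \emph{$s$-tractable} and \emph{$s$-intractable} refer to $\VCSP_s(\Gamma)$. A problem is \emph{intermediate} if it is neither solvable in polynomial time nor NP-hard under Turing reductions.

\begin{example}
Let $\gamma(x,y)$ be $0$ if $x=y$ and $1$ otherwise. Then $\VCSP_s(\{\gamma\})$ is the $|D|$-way minimum cut problem, which is tractable. If we take instead the relation consisting of all triples over $\{1,2,3\}$ with a repeated entry, we obtain the \textsc{No-Rainbow} problem, which is NP-hard~\cite{Zhuk-rainbow}. Without surjectivity, constant assignments solve both problems.
\end{example}

\paragraph*{Related Work}
The dichotomy for CSPs is due to Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk}. Finite-valued VCSPs were classified in~\cite{TZ}, and general-valued ones in~\cite{KO,KKR}. On the Boolean domain, dichotomies were proved for surjective CSPs by Creignou and H\'ebrard~\cite{CH} and for surjective VCSPs by Fulla, Uppman, and \v{Z}ivn\'y~\cite{FUZ}. For larger domains, see the survey~\cite{BKM} and Chen's framework for hardness proofs~\cite{Chen}. Zhuk~\cite{Zhuk-rainbow} showed that polymorphisms do not determine the complexity of surjective CSPs. His examples are in P or NP-complete, so they leave the existence of a dichotomy open.

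The closest work is that of Matl and \v{Z}ivn\'y~\cite{MZ}. They define classes $\SDS\subseteq\SEDS$ of languages and associate with each language $\Gamma$ a language $\fix(\Gamma)$ with one label fewer. They prove that a {\SEDS} language $\Gamma$ is $\ell$-tractable if it is {\SDS} or $\fix(\Gamma)$ is $\ell$-tractable, and that it is $s$-intractable if it is not {\SDS} and $\fix(\Gamma)$ is $s$-intractable. They deduce dichotomies for lower-bounded VCSPs over Boolean languages and over {\SEDS} languages on three elements~\cite[Theorems 32 and 34]{MZ}. From four elements onwards, it was not known whether their cases are exhaustive.

Ladner~\cite{Ladner} constructed intermediate problems in NP assuming only $\mathrm{P}\ne\mathrm{NP}$. Quasi-polynomial algorithms were obtained by Feder and Hell~\cite{FH} for full CSPs, in which every pair of variables is required to be constrained. Our problems have no restriction on the instances.

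\paragraph*{Contributions}
We determine the domain sizes for which the classification in~\cite{MZ} can be completed to a dichotomy. Some complexity assumption is unavoidable, and we use the following one.\footnote{We do not assume the Exponential Time Hypothesis, refutations of which have recently been reported; see~\cite[Theorem~2.2]{KKN}. The bound stated there, $2^{O(n/\sqrt{\log n})}$, is far above the one in (H).}
\begin{quote}
(H)\quad 3-SAT on $n$ variables cannot be solved in time $2^{O(\sqrt{n\log n})}$.
\end{quote}
On every domain with at least three elements, we give a relation and a $\{0,1\}$-valued weighted relation whose surjective problems are intermediate under (H) (Corollary~\ref{cor:three}). On every domain with at least four elements, we give a finite-valued {\SEDS} language with the same property (Theorem~\ref{thm:seds}). These languages are also neither $\ell$-tractable nor $\ell$-intractable. By the dichotomies cited above, the numbers three and four are optimal.

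The main ingredient is an unconditional deterministic $N^{O(\log N)}$ algorithm. It uses graph cuts to find implications that hold in an optimal solution, until that solution follows from boundedly many of its values. The analysis resembles the proof that tournaments have dominating sets of logarithmic size; see~\cite{MV}. The lower bound uses a set system that Adiprasito, Avvakumov, and Karasev~\cite{AAK} designed to triangulate projective space.

On larger domains we obtain intermediate surjective CSPs assuming only that NP is not contained in $\mathrm{SUBEXP}=\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{n^\varepsilon})$ (Corollary~\ref{cor:subexp}). We have not been able to weaken this to $\mathrm{P}\ne\mathrm{NP}$.

\paragraph*{Organisation}
Section~\ref{sec:cuts} contains the tools on graph cuts. Section~\ref{sec:three} treats three-element domains, and Section~\ref{sec:seds} transfers the result to {\SEDS} languages. Section~\ref{sec:large}, which is independent of these, weakens the assumption.

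\section{Partitions Respecting a Small Cut}\label{sec:cuts}

In a graph with non-negative rational edge weights, an edge \emph{crosses} $X$ if exactly one of its ends is in $X$. We write $w(X)$ for the total weight of these edges. A set function $f\ge0$ is \emph{superadditive} if $f(\emptyset)=0$ and $f(X)+f(Y)\le f(X\cup Y)$ for disjoint $X,Y$. We use the following result on the Bounded Generalised Min-Cut problem.

\begin{theorem}[{\cite[Lemma 6 and Corollary 10]{MZ}}]\label{thm:gmc}
Fix $p,q\in\mathbb{N}_0$ and $\alpha\ge1$. Given a weighted graph on $V$ and an oracle for a finite-valued superadditive $f$, let $\lambda$ be the minimum of $w(X)+f(X)$ over all $X$ with $q\le|X|\le|V|-p$. In polynomial time one can find a minimiser if $\lambda=0$, and list all such sets of value at most $\alpha\lambda$ if $\lambda>0$.
\end{theorem}

The next two lemmas produce short lists, some entry of which is compatible with a set unknown to the algorithm. In both, $c$ is a fixed positive integer and $\tau>0$ is part of the input.

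\begin{lemma}\label{lem:select}
Let $E_1,\dots,E_j$ be disjoint sets of weighted items, each set having weight at least $\tau$. In polynomial time one can list tuples from $E_1\times\dots\times E_j$ such that, for every set $Z$ of weight at most $c\tau$, some listed tuple has at most $c$ entries in $Z$.
\end{lemma}
\begin{proof}
For each $i$, divide $[0,1)$ into intervals of lengths $w(e)/w(E_i)$, one for each $e\in E_i$. A point $\theta\in[0,1)$ then selects one item from each set. List the tuples that arise; they change only at interval endpoints. A uniformly random $\theta$ selects $e$ with probability at most $w(e)/\tau$, so it selects at most $c$ items of $Z$ in expectation.
\end{proof}

\begin{lemma}\label{lem:partition}
Given a weighted graph on $V$, one can list partitions of $V$ in polynomial time such that the following holds. For every $A\subseteq V$ with $w(A)\le c\tau$ there is a listed partition in which $A$ is a union of parts, and all but at most $3c$ parts contain a non-empty set $Q$ with $w(Q)<3\tau$.
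\end{lemma}
\begin{proof}
We begin with the decomposition into strong components familiar from~\cite{BK}. Start with the single \emph{block} $V$. While some block can be divided into two non-empty sets joined by weight less than $\tau$, divide it. Any $j$ final blocks are separated from one another by $j-1$ of these divisions, so the edges between them weigh at most $(j-1)\tau$. Hence one of them sends weight less than $2\tau$ to the others. Removing such blocks one at a time, we order the blocks so that each sends weight less than $2\tau$ to later blocks.

Call a block $Q$ \emph{heavy} if $w(Q)\ge3\tau$. The edges from a heavy block to earlier blocks weigh at least $\tau$, and these edge sets are disjoint. By Lemma~\ref{lem:select}, some listed tuple selects one such edge for each heavy block, with at most $c$ selected edges crossing $A$.

At most $c$ blocks meet both $A$ and $V\setminus A$, since each contributes at least $\tau$ to $w(A)$. In the subgraph induced by such a block, $A$ defines a cut within a factor $c$ of the minimum. These cuts can be listed by Theorem~\ref{thm:gmc} with $f=0$ and $p=q=1$. There are thus polynomially many possibilities for the tuple, its crossing edges, the split blocks and their two halves. We output one partition for each, and describe it for the correct choice.

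A \emph{piece} is an unsplit block or a half of a split block. Link each unsplit heavy block whose selected edge does not cross $A$ to the piece containing the other end of that edge. The parts are the unions of pieces connected by links. Then $A$ is a union of parts. Links lead to earlier blocks, so every part contains a piece with no outgoing link. That piece is one of at most $2c$ halves, one of at most $c$ blocks whose selected edge crosses $A$, or a block that is not heavy.
\end{proof}

\section{Intermediate Problems on Three Elements}\label{sec:three}

In this section $D=\{1,\dots,k\}$ for a fixed $k\ge3$.

\begin{definition}
For $(x_0,x_1,x_2,y_0,y_1,y_2)\in D^6$, let $a_i$ be the statement $x_i=1$ and $b_i$ the statement $y_i=2$. The relation $R$ consists of the tuples satisfying
\begin{gather}
b_i\Rightarrow(a_0\Leftrightarrow a_i)\quad\text{and}\quad a_i\Rightarrow(b_0\Leftrightarrow b_i)\qquad\text{for }i=1,2,\tag{R1}\\
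(a_0\wedge b_0)\Rightarrow(a_1\wedge b_1)\vee(a_2\wedge b_2).\tag{R2}
\end{gather}
The weighted relation $\gamma_R$ is $0$ on $R$ and $1$ elsewhere.
\end{definition}

The definition is symmetric in the $a_i$ and the $b_i$. A tuple in which all $a_i$ are false belongs to $R$. Moreover, (R1) implies
\begin{equation}\label{eq:reverse}
(a_i\wedge b_0)\Rightarrow a_0\qquad\text{for }i=1,2.
\end{equation}
So although we may not know which alternative in (R2) a solution takes, either one leads back to $a_0$. The algorithm relies on this.

\subsection{A Quasi-Polynomial Algorithm}

Fix $l$ and consider an instance of $\VCSP_l(\{\gamma_R\})$ with $n\ge\sum_d l(d)$ variables. After scaling, the weights are integers. If $l(1)=0$ or $l(2)=0$, any assignment omitting that label has value $0$. We therefore assume $l(1),l(2)\ge1$ and put
\[
m=\max(l(1),l(2)),\qquad c=56m,\qquad K=64mc.
\]
The value of an assignment $s$ depends only on $s^{-1}(1)$ and $s^{-1}(2)$. Accordingly, a \emph{solution} is a pair of disjoint sets $(A,B)$ with $|A|\ge l(1)$, $|B|\ge l(2)$ and $|V\setminus(A\cup B)|\ge\sum_{d\ge3}l(d)$. We denote the scope of a constraint by $(x_0,x_1,x_2,y_0,y_1,y_2)$.

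For the analysis, fix an optimal solution $(A,B)$ with $|A|+|B|$ as small as possible, and let $\lambda$ be its value. Call a constraint \emph{bad} if $(A,B)$ violates it. Let $\Lambda$ be the least of $1,2,4,\dots$ that exceeds $\lambda$, and let $\tau=\Lambda/(28m)$. Then
\begin{equation}\label{eq:minimal}
\text{every solution $(A',B')$ with $|A'|+|B'|<|A|+|B|$ has value at least $\Lambda/2$.}
\end{equation}
Indeed, its value is at least $\lambda+1\ge\Lambda/2$.

For a digraph $H$ on $V$, let $H(T)$ be the set of vertices reachable from $T$, including $T$ itself. A pair of digraphs $(H_1,H_2)$ is \emph{sound} if $H_1(A)=A$ and $H_2(B)=B$. In that case let $\kappa_1$ and $\kappa_2$ be the numbers of source strongly connected components of $H_1[A]$ and $H_2[B]$.

\begin{lemma}\label{lem:progress}
Given the instance, $\Lambda$ and $(H_1,H_2)$, one can compute in polynomial time a list of pairs of digraphs with the following property. If $(H_1,H_2)$ is sound and $\max(\kappa_1,\kappa_2)>K$, then some listed pair is sound and its parameters satisfy $\kappa_1'\kappa_2'\le(1-\frac1{32m})\kappa_1\kappa_2$.
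\end{lemma}
\begin{proof}
For $Y\subseteq V$, define a graph $G_Y$ on $V$ with cut function $w_Y$ as follows. For each constraint and each $i\in\{1,2\}$ with $y_i\in Y$, it has an edge $x_0x_i$ carrying the weight of the constraint. Symmetrically, $G'_X$ has an edge $y_0y_i$ whenever $x_i\in X$. If $Y\subseteq B$, then by (R1) every edge of $G_Y$ crossing $A$ comes from a bad constraint. Hence $w_Y(A)\le2\lambda<c\tau$.

A \emph{$Y$-update} of $H_1$ is obtained by making the following choices.
\begin{enumerate}
\item Take a partition from the list that Lemma~\ref{lem:partition} gives for $G_Y$.
\item For each part $P$, let $E(P)$ be the set of constraints with $x_0\in P$, $y_0\in Y$ and $x_1,x_2\notin H_1(P)$. These sets are disjoint. Apply Lemma~\ref{lem:select} to those of weight at least $\tau$, take a listed tuple, and discard at most $c$ of its constraints.
\item Add to $H_1$ all arcs inside each part, and the arcs $x_1\to x_0$ and $x_2\to x_0$ for each retained constraint.
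\end{enumerate}
We list $(H_1',H_2)$ for all $H_2(U)$-updates $H_1'$ of $H_1$, where $U\subseteq V$ and $|U|\le K$. We do the same with the two sides exchanged. This takes polynomial time.

To analyse the list, choose one \emph{root} in each source component of $H_1[A]$, and let $T_1$ be the set of roots. Thus $H_1(T_1)=A$. For $u\in T_1$, let $\Pi(u)$ be the set of vertices reachable from $u$ and from no other root. These sets are disjoint, and $u\in\Pi(u)\subseteq A$. Call $u$ \emph{$Y$-weak} if there is a non-empty $Q_u\subseteq\Pi(u)$ such that
\begin{itemize}
\item $w_Y(Q_u)<3\tau$, and
\item the constraints with $x_0\in Q_u$, $y_0\in Y$ and $x_1,x_2\notin H_1(\{u\})$ weigh less than $\tau$ in total.
\end{itemize}
Otherwise call $u$ \emph{$Y$-strong}. Define $T_2\subseteq B$, and $X$-weak and $X$-strong roots in $T_2$, symmetrically.

\paragraph*{Claim 1.} \emph{If $Y\subseteq B$ and $j$ roots in $T_1$ are $Y$-strong, then some $Y$-update is sound and decreases $\kappa_1$ by at least $(j-4c)/2$.}

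Take the partition that Lemma~\ref{lem:partition} guarantees for $A$. The bad constraints weigh less than $c\tau$, so in step 2 we can take a tuple with at most $c$ bad constraints and discard exactly those. No new arc leaves $A$. For arcs inside parts this is clear, and for the others it follows from \eqref{eq:reverse}, as $y_0\in B$.

Call a root \emph{dominated} if it is reachable from another root after the update. Let $u$ be a $Y$-strong root and let $P\subseteq A$ be its part. If $P\not\subseteq\Pi(u)$, then some vertex of $P$ is reachable from another root, so $u$ is dominated.

Suppose instead that $P\subseteq\Pi(u)$. Then $P$ determines $u$, and $H_1(P)=H_1(\{u\})$. With at most $3c$ exceptions, $P$ contains a non-empty $Q$ with $w_Y(Q)<3\tau$. As $u$ is strong, $E(P)$ then weighs at least $\tau$. With at most $c$ further exceptions, the constraint selected from $E(P)$ is retained. It is not bad and has $x_0\in A$ and $y_0\in B$, so (R2) gives $x_i\in A$ for some $i\in\{1,2\}$. Since $x_i\notin H_1(\{u\})$, it is reachable from another root. The new arcs lead from $x_i$ through $x_0$ to $u$. Altogether, at least $j-4c$ roots are dominated.

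After the update, every source component within $A$ contains a root. If it contains a dominated root, then it contains at least two roots, and all of them are dominated. So $d$ dominated roots leave at most $(\kappa_1-d)+d/2$ source components. This proves Claim 1.

\paragraph*{Claim 2.} \emph{There are $d\in\{1,2\}$ with $\kappa_d>K$ and $U\subseteq T_{3-d}$ with $|U|\le K$ such that at least $\kappa_d/(8m)$ roots in $T_d$ are $H_{3-d}(U)$-strong.}

Suppose not, and assume by symmetry that $\kappa_1>K$. Let $U_1$ be a uniformly random $m$-subset of $T_1$. If $\kappa_2>K$, let $U_2$ be an independent uniformly random $m$-subset of $T_2$; otherwise let $U_2=T_2$. Put $X=H_1(U_1)$ and $Y=H_2(U_2)$.

The probability that $U_1$ contains a $Y$-strong root is less than $1/8$. If $\kappa_2>K$, the same holds for $U_2$ and $X$-strong roots. Consider the bad constraints with some $x_i$ in $\bigcup_{u\in U_1}\Pi(u)$. Their expected weight is at most $3m\lambda/\kappa_1$, so it reaches $\Lambda/4$ with probability at most $12m/K<1/2$. Fix $U_1,U_2$ for which none of these events occurs.

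Let $A'=\bigcup_{u\in U_1}Q_u$. Let $B'=\bigcup_{v\in U_2}Q_v$ if $\kappa_2>K$, and $B'=B$ otherwise. Then $A'\subseteq X\subseteq A$ and $B'\subseteq Y\subseteq B$. Since the sets in each union are non-empty and disjoint, $(A',B')$ is a solution. Also $A'\ne A$, because $A'$ omits the roots outside $U_1$. We divide the constraints that $(A',B')$ violates into three groups.
\begin{enumerate}
\item[(i)] Bad constraints. Each has some $x_i\in A'$, so together they weigh less than $\Lambda/4$.
\item[(ii)] Other constraints that give an edge of $G_Y$ crossing $A'$ or an edge of $G'_X$ crossing $B'$. The first kind weigh at most $\sum_{u\in U_1}w_Y(Q_u)<3m\tau$. The second kind obey the same bound if $\kappa_2>K$. They do not occur otherwise, since only bad constraints give edges of $G'_X$ crossing $B$.
\item[(iii)] The rest. As $A'\subseteq X$ and $B'\subseteq Y$, these satisfy (R1) under $(A',B')$. They therefore violate (R2), so $x_0\in A'$ and $y_0\in B'$. If $x_i\in X$ for some $i\in\{1,2\}$, the absence of crossing edges gives first $y_i\in B'$ and then $x_i\in A'$, and (R2) would hold. Hence $x_1,x_2\notin X$. Since the roots in $U_1$ are $Y$-weak, these constraints weigh less than $m\tau$.
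\end{enumerate}
The value of $(A',B')$ is thus less than $\Lambda/4+7m\tau=\Lambda/2$, contradicting \eqref{eq:minimal}. This proves Claim 2.

By the two claims, some listed pair is sound, leaves $\kappa_{3-d}$ unchanged, and decreases $\kappa_d$ by at least $\frac12(\frac{\kappa_d}{8m}-4c)$. As $\kappa_d>64mc$, this is at least $\kappa_d/(32m)$.
\end{proof}

\begin{theorem}\label{thm:upper}
For every fixed $l$, both $\VCSP_l(\{\gamma_R\})$ and $\VCSP_l(\{R\})$ can be solved in time $N^{O(\log N)}$.
\end{theorem}
\begin{proof}
Try each of the polynomially many candidates for $\Lambda$. Start from two digraphs without arcs, and apply Lemma~\ref{lem:progress} recursively to depth $\lceil64m\ln n\rceil$. For every pair $(H_1,H_2)$ encountered and all $T_1,T_2\subseteq V$ of size at most $K$, test whether $(H_1(T_1),H_2(T_2))$ is a solution. Return the best one found.

The initial pair is sound and has $\kappa_1\kappa_2\le n^2$. For the correct $\Lambda$, some branch therefore reaches a sound pair with $\kappa_1,\kappa_2\le K$, at which $(A,B)$ is tested. An instance over $R$ is satisfiable exactly when the corresponding unit-weight instance over $\gamma_R$ has optimal value $0$.
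\end{proof}

\subsection{A Lower Bound}

Identifying variables in $R$ gives three simpler constraints:
\begin{align*}
E_1(x,x';y)&=R(x,x',x,y,y,y), &&\text{which says } y=2\Rightarrow(x=1\Leftrightarrow x'=1),\\
E_2(y,y';x)&=R(x,x,x,y,y',y), &&\text{which says } x=1\Rightarrow(y=2\Leftrightarrow y'=2),\\
F(x,y)&=E_1(x,y;y), &&\text{which says } (x,y)\ne(1,2).
\end{align*}

\begin{lemma}\label{lem:reduction}
Let $\varphi$ be a CNF formula whose variables are divided into $t$ groups of size at most $r$. Suppose that each clause has at most three literals or involves at most two groups. In time $|\varphi|^{O(1)}2^{O(r+t\log(r+1))}$ one can construct an instance over $R$ that has a surjective solution if and only if $\varphi$ is satisfiable.
\end{lemma}
\begin{proof}
We may assume that $\varphi$ has at least $k$ variables. Each literal belongs to the group of its variable. Following~\cite{AAK}, let $\mathcal F$ consist of the sets of literals that contain at most one literal from each group, with the possible exception of one group. This family is closed under subsets. It contains all sets of size at most two and all sets within one group, and $|\mathcal F|\le t4^r(2r+1)^t$.

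As observed in~\cite{AAK}, it has an exchange property: if $J,L\in\mathcal F$ are not both empty, then $J\cup\{g\}\in\mathcal F$ for some $g\in L$, or $L\cup\{g\}\in\mathcal F$ for some $g\in J$. This is clear if one set is empty. Otherwise take a group in which $J$ has the most literals. If $L$ has a literal in that group, it can be added to $J$. If not, a literal of $J$ in that group can be added to $L$.

The instance has variables $u_J,v_J$ for $J\in\mathcal F$, and the following constraints.
\begin{enumerate}
\item[(a)] $E_1(u_J,u_{J\cup\{g\}};v_L)$ and $E_2(v_J,v_{J\cup\{g\}};u_L)$, whenever $g\in L\in\mathcal F$ and $J\cup\{g\}\in\mathcal F$.
\item[(b)] $R(u_\emptyset,u_{\{p\}},u_{\{\neg p\}},v_\emptyset,v_{\{p\}},v_{\{\neg p\}})$ for each variable $p$ of $\varphi$.
\item[(c)] For each clause, one constraint $F(u_J,v_L)$, where $J,L\in\mathcal F$ and $J\cup L$ is the set of negations of its literals.
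\end{enumerate}

Let $M$ be the set of true literals in a satisfying assignment. Put $u_J=1$ and $v_J=2$ for $J\subseteq M$. Give the remaining variables labels from $\{3,\dots,k\}$, using each at least once. This is surjective and satisfies (a)--(c).

Conversely, given a surjective solution, choose $J,L$ with $u_J=1$, $v_L=2$ and $|J|+|L|$ minimal. To ensure that such a pair exists, we must prevent labels $1$ and $2$ from appearing only on other variables. For this we add the following constraints, in which $z$ ranges over all variables of the instance.
\begin{enumerate}
\item[(d)] $F(v_J,z)$ and $F(z,u_J)$ for all $J\in\mathcal F$.
\end{enumerate}
The assignment of the previous paragraph satisfies (d), since no $v_J$ is $1$ and no $u_J$ is $2$. In any surjective solution, (d) forces these same two conditions. Hence label $1$ occurs on some $u_J$ and label $2$ on some $v_L$, as required.

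Suppose that $J,L$ are not both empty. By the exchange property and symmetry, we may assume $J\cup\{g\}\in\mathcal F$ for some $g\in L$. Then (a) gives $u_{J\cup\{g\}}=1$, and the constraint $E_2(v_{L\setminus\{g\}},v_L;u_{J\cup\{g\}})$ gives $v_{L\setminus\{g\}}=2$. This contradicts minimality. Hence $u_\emptyset=1$ and $v_\emptyset=2$.

By (b), for each variable $p$ we can choose $g\in\{p,\neg p\}$ with $u_{\{g\}}=1$ and $v_{\{g\}}=2$. Let $M$ be the set of chosen literals. Induction using (a) gives $u_J=1$ and $v_J=2$ for all $J\in\mathcal F$ contained in $M$. By (c), $M$ falsifies no clause.
\end{proof}

\begin{theorem}\label{thm:lower}
Suppose that $\VCSP_s(\{R\})$ or $\VCSP_s(\{\gamma_R\})$ is solvable in polynomial time. Then \textup{(H)} fails and $\mathrm{FPT}=\mathrm{W}[1]$.
\end{theorem}
\begin{proof}
In either case we can decide the instances of Lemma~\ref{lem:reduction} in polynomial time. For 3-SAT on $n$ variables, take $r=\lceil\sqrt{n\log n}\rceil$ and $t=\lceil n/r\rceil$, balancing the parameters as in~\cite{FPP}. This gives time $2^{O(\sqrt{n\log n})}$.

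To find a $t$-clique in a graph with $n$ vertices, let each of $t$ groups of $r=\lceil\log_2 n\rceil$ variables encode a vertex. For every two groups, add clauses excluding each pair of strings that does not encode an edge. The running time is $(n(r+1)^t)^{O(1)}\le f(t)\,n^{O(1)}$ for a computable $f$.
\end{proof}

\begin{corollary}\label{cor:three}
Assume \textup{(H)}. On every domain with at least three elements, $\VCSP_s(\{R\})$ and $\VCSP_s(\{\gamma_R\})$ are intermediate, and the two languages are neither $\ell$-tractable nor $\ell$-intractable.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:lower} excludes polynomial time for $l\equiv1$. By Theorem~\ref{thm:upper}, NP-hardness for any $l$ would give an $n^{O(\log n)}$ algorithm for 3-SAT, contradicting (H).
\end{proof}

The same proof works with (H) replaced by the two assumptions $\mathrm{FPT}\ne\mathrm{W}[1]$ and $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{O(\log n)})$.

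\section{{\SEDS} Languages on Four Elements}\label{sec:seds}

We recall the classes from~\cite{MZ}. Consider weighted relations on $\{0,1,\dots,k\}$, normalised so that $\gamma\ge0$ and $\gamma(\boldsymbol 0)=0$. The \emph{support} of a tuple is its set of non-zero coordinates, and $\boldsymbol 1_X$ denotes the $0/1$ tuple with support $X$. In each of the following conditions, one constant $\alpha$ must work for all $\gamma$ in the language.
\begin{itemize}
\item A language is {\SIM} if $\gamma(\boldsymbol x)\le\alpha\gamma(\boldsymbol y)$ whenever $\boldsymbol x$ and $\boldsymbol y$ have the same support.
\item It is {\SDS} if this holds whenever the support of $\boldsymbol x$ is contained in that of $\boldsymbol y$.
\item It is {\SEDS} if it is {\SIM} and its Boolean restriction is {\EDS}, that is, $\gamma(\boldsymbol 1_{X\setminus Y})\le\alpha(\gamma(\boldsymbol 1_X)+\gamma(\boldsymbol 1_Y))$ for all $X,Y$.
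\end{itemize}
The language $\fix(\Gamma)$ on $\{1,\dots,k\}$ is obtained by fixing arbitrary sets of arguments to $0$.

\begin{remark}
This is the class {\SEDS} as described in~\cite{MZ}, namely the languages approximable by {\EDS} languages, and it is the condition used in the proofs there (see~\cite[Lemma~21]{MZ}). The inequality printed in~\cite[Definition~18]{MZ} subtracts the sets label by label. Taken literally, that would force $\SEDS=\SDS$ for $k\ge2$, as one sees by applying it to two tuples with equal support. The reduction to $\fix(\Gamma)$ would then have no role, so we use the form above.
\end{remark}

For $k\ge3$, let $\Delta=\{\delta,\hat\gamma\}$ be the following language on $\{0,1,\dots,k\}$:
\[
\delta(x,y)=\begin{cases}1&\text{if exactly one of $x,y$ is $0$,}\\0&\text{otherwise,}\end{cases}
\qquad
\hat\gamma(\boldsymbol x)=\begin{cases}0&\text{if }\boldsymbol x=\boldsymbol 0,\\1+\gamma_R(\boldsymbol x)&\text{if no entry is $0$,}\\1&\text{otherwise.}\end{cases}
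\]

\begin{theorem}\label{thm:seds}
The language $\Delta$ is {\SEDS}. For every $l$, $\VCSP_l(\Delta)$ can be solved in time $N^{O(\log N)}$, and $\VCSP_s(\{R\})$ reduces to $\VCSP_s(\Delta)$ in polynomial time.

Consequently, under \textup{(H)}, every {\SEDS} language on a given domain is $\ell$-tractable or $\ell$-intractable if and only if the domain has at most three elements.
\end{theorem}
\begin{proof}
The language is {\SIM} with $\alpha=2$. On Boolean tuples, $\hat\gamma$ is increasing and $\delta$ is a cut function, so both satisfy the {\EDS} inequality.

The algorithm follows~\cite[Theorem~24]{MZ}. Let $w$ be the cut function given by the $\delta$-constraints. Let $f(X)$ be the weighted sum, over the $\hat\gamma$-constraints, of one sixth of the number of positions occupied by variables in $X$. This function is additive. With $h=w+f$, every assignment with support $X$ has value between $h(X)$ and $12h(X)$.

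Apply Theorem~\ref{thm:gmc} with $p=l(0)$, $q=\sum_{d\ge1}l(d)$ and $\alpha=12$. A set with $h(X)=0$ yields an assignment of value $0$. If there is none, the support of an optimal assignment is among the listed sets. For each listed $X$, the objective on assignments with support $X$ is a constant plus an instance over $\gamma_R$ on $X$. We solve that instance by Theorem~\ref{thm:upper}.

For the reduction, take an instance over $R$ with variables $V$ and $W$ constraints. Replace $R$ by $\hat\gamma$ with weight $1$. Add $\delta$ with weight $W+1$ on every pair from $V$, and add one isolated variable $z$. In a surjective assignment of value at most $W$, the variables of $V$ are all zero or all non-zero. Surjectivity excludes the first case and then forces $z=0$. So such an assignment exists exactly when the original instance has a surjective solution.

Under (H), the proof of Corollary~\ref{cor:three} now shows that $\VCSP_s(\Delta)$ is intermediate and that $\Delta$ is neither $\ell$-tractable nor $\ell$-intractable. The dichotomy on smaller domains is~\cite[Theorems 32 and 34]{MZ}.
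\end{proof}

\section{Weakening the Assumption on Larger Domains}\label{sec:large}

The square root in (H) cannot be avoided by choosing a better family in Lemma~\ref{lem:reduction}. Frankl, Pach, and P\'alv\"olgyi~\cite{FPP} proved that a family on $n$ points that contains the singletons and has the exchange property has size $2^{\Omega(\sqrt n)}$. We get past this by replacing the size of a set with a counter of $q$ digits. The last step in the proof of Lemma~\ref{lem:qp} adapts their argument.

Fix $q\ge1$ and take the domain $\{0,\dots,q\}\cup\{\mathsf a,\mathsf b\}$. We call $\mathsf a$ and $\mathsf b$ \emph{marks}. The \emph{height} $\bar x$ of a label $x$ is $q$ if $x$ is a mark, and $x$ otherwise. For $0\le i<q$, define two non-decreasing maps on heights:
\[
t_i(h)=\begin{cases}h&\text{if }h\le i,\\q&\text{otherwise,}\end{cases}
\qquad
e_i(h)=\begin{cases}i&\text{if }h<q,\\q&\text{otherwise.}\end{cases}
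\]

\begin{definition}
The language $\Gamma_q$ consists of the unary relations $\{0\},\dots,\{q-1\}$ and the relations $U_0,\dots,U_{q-1},S$. Here $U_i(x,y,y',g,z)$ holds if
\begin{gather}
\bar z=\min(t_i(\bar x),e_i(\bar g)),\tag{U1}\\
\bar y=q\Rightarrow\bar g=q\qquad\text{and}\qquad\bar g=q\Rightarrow\bar y'=\bar y,\tag{U2}\\
\{x,y\}=\{\mathsf a,\mathsf b\}\Rightarrow y'=y.\tag{U3}
\end{gather}
The relation $S(p,p',x,y,z)$ holds if $(p,p')=(q,q)$, or if $(p,p')=(\mathsf a,\mathsf b)$ and exactly one of $x,y,z$ has height $q$.
\end{definition}

\begin{lemma}\label{lem:qp}
$\VCSP_s(\Gamma_q)$ can be solved in time $N^{O(\log^{q+1}N)}$.
\end{lemma}
\begin{proof}
Let $n=|V|\ge2$, $C=\lceil\log_2n\rceil$ and $T=C(C+1)^q+1$. A \emph{switch} is a variable in one of the first two positions of an $S$-constraint. A \emph{height function} is a map $V\to\{0,\dots,q\}$ that satisfies (U1), (U2) and the unary constraints, and equals $q$ on switches. Each of these conditions is preserved by pointwise minima. Hence, if some height function meets given lower bounds, there is a least one, and arc consistency finds it in polynomial time~\cite{JC}.

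The algorithm tries all $v_0,\dots,v_q,x,y\in V$ and all $G\subseteq V$ with $|G|\le2T$. It computes the least height function $\sigma_G$ that has $\sigma_G(v_d)\ge d$ for all $d$ and equals $q$ on $G$, if there is one. It then relabels $x$ with $\mathsf a$ and $y$ with $\mathsf b$. It propagates the marks by (U3) and by the rule $p=\mathsf a\Leftrightarrow p'=\mathsf b$ of the $S$-constraints. It accepts if no conflict occurs and the result is a surjective solution.

Suppose that there is a surjective solution $s$ but the algorithm never accepts. Fix $v_d$ with $s(v_d)=d$, and let $W$ be the set of variables of height $q$ under $s$. For every $G\subseteq W$, the function $\sigma_G$ exists and is at most $\bar s$. In particular, $\sigma_G(v_d)=d$. Choose an inclusion-minimal $G\subseteq W$ with $\sigma_G^{-1}(q)=W$.

If $|G|\le2T$, take $x,y$ with $s(x)=\mathsf a$ and $s(y)=\mathsf b$. Propagation only places marks that are present in $s$, and the variables of height $q$ are the same as in $s$. So the algorithm accepts. Hence $|G|>2T$.

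For $h\in G$ write $\sigma^h=\sigma_{G\setminus\{h\}}$. For a variable $v$, let $\supp(v)=\{h\in G:\sigma^h(v)<q\}$. Minimality of $G$ gives $\supp(h)=\{h\}$ for $h\in G$. The switches and $v_q$ have empty support. The \emph{type} of $v$ is $(c_0,\dots,c_{q-1})$, where $c_i=|\{h\in G:\sigma^h(v)=i\}|$. We order types lexicographically, and call two variables \emph{alike} if every $\sigma^h$ agrees on them.

\paragraph*{Claim.} \emph{If $x,y$ have the same type and disjoint non-empty supports, then some $z$ with $\supp(z)\subseteq\supp(x)\cup\supp(y)$ has a larger type.}

Both $x$ and $y$ have height $q$ under some $\sigma^h$, so they lie in $W$. Consider the run that starts from $\sigma_{\{x,y\}}$ and marks $x$ and $y$, and propagate by (U3) first. By (U2), this only marks variables of height $q$ under $\sigma_{\{x,y\}}$.

As long as the constraints applied have $\supp(g)=\emptyset$, (U2) shows that every variable marked $\mathsf a$ is alike to $x$ and every variable marked $\mathsf b$ is alike to $y$. If this lasted to the end, there would be no conflict, and neither $v_q$ nor a switch would be marked. The algorithm would then accept.

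So there is a first applied constraint $U_i(\tilde x,\tilde y,y',g,z)$ with $\supp(g)\ne\emptyset$. By symmetry, let $\tilde x$ be alike to $x$ and $\tilde y$ to $y$. By (U2), $\supp(g)\subseteq\supp(y)$. By (U1), $\sigma^h(z)$ equals $t_i(\sigma^h(x))$ for $h\in\supp(x)$, equals $i$ for $h\in\supp(g)$, and equals $q$ otherwise. Thus $z$ has the same $c_0,\dots,c_{i-1}$ as $x$ and a larger $c_i$. This proves the claim.

\medskip
A uniformly random $T$-subset of $G$ contains a given set of more than $C$ elements with probability at most $2^{-C-1}<1/n$. So some $T$-subset $Z$ contains no support of size greater than $C$. While $Z$ is non-empty, choose a variable of largest type among those with non-empty support inside $Z$, and delete its support from $Z$. Such a variable exists because singletons are supports. By the claim, the chosen types strictly decrease. They lie in $\{0,\dots,C\}^q$, and each step deletes at most $C$ elements. Hence $T\le C(C+1)^q$, a contradiction.
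\end{proof}

For the lower bound we use positive 1-in-3-SAT, which is NP-complete~\cite{Schaefer}.

\begin{lemma}\label{lem:counter}
Positive 1-in-3-SAT on $n$ variables reduces to $\VCSP_s(\Gamma_q)$ in time $2^{O(n^{1/q}\log n)}$.
\end{lemma}
\begin{proof}
Let the formula have variables $1,\dots,n$ and at least one clause, and let $\beta=\lceil(n+1)^{1/q}\rceil$. Consider partial maps $J$ from $\{1,\dots,n\}$ to the \emph{levels} $\{0,\dots,q-1\}$. Let $\max J$ be the largest element in the domain of $J$, or $0$ if $J$ is empty, and put
\[
\nu(J)=\sum_{j\in\operatorname{dom}J}\beta^{\,q-1-J(j)}.
\]
Let $\mathcal F$ consist of those $J$ that use each level at most $\beta-1$ times and satisfy $\nu(J')\le\max J'$ for every restriction $J'$ of $J$, including $J$ itself. Then $|\mathcal F|\le(n+1)^{q\beta}$. The family is closed under restrictions, and contains the map $\langle g\rangle$ that sends only $g$ to $q-1$.

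For $J\in\mathcal F$ and a variable $g\ge\max J$, define a level $i=i(J,g)$ as follows. If $g=\max J$, let $i=J(g)$. Otherwise let $i$ be the largest level that $J$ uses fewer than $\beta-1$ times. It exists because $\nu(J)\le n-1<\beta^q-1$. Obtain $J^g$ from $J$ by deleting the elements at levels greater than $i$ and sending $g$ to $i$.

We check that $J^g\in\mathcal F$. In the first case, $J^g$ is a restriction of $J$. In the second, $\nu(J^g)=\nu(J)+1\le g$. This deals with the restrictions containing $g$, and the others are restrictions of $J$.

The instance has variables $x_J$ for $J\in\mathcal F$, two variables $p,p'$, and $q$ variables fixed to $0,\dots,q-1$ by unary constraints. For all $J,L\in\mathcal F$ with $L$ non-empty and $g=\max L\ge\max J$, it has the constraint
\[
U_{i(J,g)}\bigl(x_J,\ x_L,\ x_{L-g},\ x_{\langle g\rangle},\ x_{J^g}\bigr),
\]
where $L-g$ is $L$ with $g$ deleted. For each clause $(g_1,g_2,g_3)$, it has the constraint $S(p,p',x_{\langle g_1\rangle},x_{\langle g_2\rangle},x_{\langle g_3\rangle})$.

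Given a satisfying assignment, put $(p,p')=(\mathsf a,\mathsf b)$. Let $x_J$ be the least level that $J$ gives to a false variable, or $q$ if there is none. Then (U1), (U2) and the $S$-constraints hold, and (U3) is vacuous. As $x_\emptyset=q$, the solution is surjective.

Conversely, take a surjective solution. Suppose that $\{x_J,x_L\}=\{\mathsf a,\mathsf b\}$ for some $J,L$, and choose such a pair with $|J|+|L|$ minimal and $g=\max L\ge\max J$. Then $L$ is non-empty, and (U3) gives $x_{L-g}=x_L$, contradicting minimality. So one of the marks occurs on $p$ or $p'$, and thus $(p,p')=(\mathsf a,\mathsf b)$. Setting $g$ true exactly when $x_{\langle g\rangle}$ has height $q$ satisfies the formula.
\end{proof}

\begin{corollary}\label{cor:subexp}
If $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, then the surjective CSP over $\Gamma_q$ is intermediate for all sufficiently large $q$.
\end{corollary}
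\begin{proof}
The class SUBEXP contains quasi-polynomial time and is closed under polynomial-time Turing reductions. So by Lemma~\ref{lem:qp}, none of these problems is NP-hard. If infinitely many of them were in P, then Lemma~\ref{lem:counter} would put an NP-complete problem in SUBEXP.
\end{proof}

\section{Conclusions}

Under (H), surjective CSPs and finite-valued surjective VCSPs have a dichotomy exactly on domains with at most two elements, and {\SEDS} languages have one exactly on domains with at most three. In particular, the cases in the conditional classification of~\cite{MZ} are not exhaustive. A classification of three-element languages, proposed there as the next step, will need a case between polynomial time and NP-hardness.

Three questions remain. Does $\mathrm{P}\ne\mathrm{NP}$ alone imply that some surjective CSP is intermediate? Is every surjective CSP on three elements either NP-hard or solvable in quasi-polynomial time? Finally, our examples do not separate $s$-tractability from $\ell$-tractability, so the question from~\cite{MZ} of whether these coincide is still open.

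\end{document}
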